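\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fld}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Defn}[1]{\textbf{#1}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tor}{Tor}

\title[Lattice polytopes and linear forms of square zero]{Lattice polytopes and lattice spheres: Linear forms of square zero, $\gamma$-positivity and cubical lower bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

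\begin{abstract}
We study linear forms of square zero on face rings, with operators as coefficients.

\vspace*{2mm}

We write the $h^\ast$-polynomial of a Gorenstein lattice polytope as a sum over certain links in any unimodular triangulation, and use such forms to control the summands. This proves a conjecture of Ferroni and Higashitani: if the triangulation is flag, then the $h^\ast$-polynomial is $\gamma$-positive.

\vspace*{2mm}

A second application is Adin's generalized lower bound conjecture for the cubical spheres that immerse in a cube.
\end{abstract}

\maketitle

\section{Lattice polytopes and symmetric polynomials}

Let $P\subset\R^d$ be a lattice polytope of dimension $d$, and let $\cone(P)\subset\R^{d+1}$ be the cone over $P\times\{1\}$. Counting the lattice points of this cone by their last coordinate, the \Defn{height}, gives the Ehrhart series
\[\mathrm{Ehr}_P(t)\ =\ \frac{h^\ast_P(t)}{(1-t)^{d+1}}.\]
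The polytope is \Defn{Gorenstein of index $a$} if there is a lattice point $p$ of height $a$ with
\[\cone^\circ(P)\cap\Z^{d+1}\ =\ p+\cone(P)\cap\Z^{d+1}.\]
In that case $h^\ast_P$ is symmetric of degree $s=d+1-a$. Adiprasito, Papadakis and Petrotou \cite{APP25} proved that it is unimodal if $P$ also has the integer decomposition property (IDP), as Ohsugi and Hibi had conjectured.

How much more is true? Ferroni \cite{Fer26b} showed that unimodality fails for IDP polytopes that are not Gorenstein. So we keep the symmetry, and look at the unique expansion
\[h^\ast_P(t)\ =\ \sum_{j}\gamma_j(P)\,t^j(1+t)^{s-2j}.\]
The polynomial is \Defn{$\gamma$-positive} if all $\gamma_j(P)$ are nonnegative. This implies unimodality and is much stronger. It fails for some reflexive IDP polytopes \cite{Fer26a}, so a further hypothesis is needed. Recall that a simplicial complex is \Defn{flag} if every set of pairwise adjacent vertices is a face.

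\begin{conj}[Ferroni--Higashitani {\cite[Conjecture 3.28]{FH}}]\label{conj:FH}
A Gorenstein lattice polytope with a regular flag unimodular triangulation has a $\gamma$-positive $h^\ast$-polynomial.
\end{conj}

The best known case, due to Br\"and\'en \cite{Branden}, is that of order polytopes of graded posets. The question is raised again in \cite{Fer26b}. By work of Athanasiadis \cite{Ath} and of Bruns and R\"omer \cite{BR}, the polynomial in question is the $h$-polynomial of a simplicial polytope. Their constructions change the triangulation, however, and give no control over flagness. We prove the conjecture, and regularity turns out to be unnecessary.

\begin{thm}\label{thm:main}
If a Gorenstein lattice polytope $P$ has a flag unimodular triangulation, then $\gamma_j(P)\ge0$ for all $j$.
\end{thm}

Our second result concerns lattice spheres, in the sense of \cite{APP25}, whose cells are unit cubes. More precisely, a \Defn{cubical complex} is a finite regular CW complex whose closed cells are combinatorial cubes, any two of which meet in a common, possibly empty, face. It is a \Defn{cubical $m$-sphere} if it is a homology manifold with the homology of $S^m$, both over $\Z/2\Z$. For such a complex $X$, Adin \cite{Adin} defined the \Defn{cubical $h$-vector} by
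\[h^c_0=2^m,\qquad h^c_i+h^c_{i+1}\ =\ \sum_{v\text{ vertex of }X}h_i(\lk v)\qquad(0\le i\le m).\]
It is symmetric, and he asked about the following for boundaries of cubical polytopes.

\begin{conj}[Cubical generalized lower bound conjecture \cite{Adin,BBC}]\label{conj:Adin}
We have
\[h^c_0\ \le\ h^c_1\ \le\ \dots\ \le\ h^c_{\lfloor (m+1)/2\rfloor}.\]
\end{conj}

The inequality $h^c_1\le h^c_2$ is an earlier conjecture of Jockusch \cite{Jockusch}. The first inequality is known, and so is the case $m=4$, see \cite{Klee}. If the conjecture is true, it describes the closed cone of face vectors of cubical polytopes \cite{AKN}.

Call two edges of $X$ \Defn{parallel} if they are equivalent under the relation generated by being opposite in a square. We say that $X$ \Defn{immerses in a cube} if no two edges at a common vertex are parallel. This holds whenever the graph of $X$ is a subgraph of the graph of some cube. It therefore holds for cubical zonotopes, for mirror complexes and for neighborly cubical polytopes.

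\begin{thm}\label{thm:cubical}
The inequalities of Conjecture~\ref{conj:Adin} hold for every cubical $m$-sphere, $m\ge2$, that immerses in a cube.
\end{thm}

\subsection*{Idea and setup}
Dividing a module by a Lefschetz element multiplies its Hilbert series by $1-t$, up to the middle degree. Both conjectures instead involve \emph{division} by $1+t$. This calls for a linear form $\delta$ with $\delta^2=0$ that is as close to exact as possible. Face rings are reduced, so the coefficients of $\delta$ have to be operators rather than scalars. For a cubical complex, the reflections of the cubes supply these operators. For a flag sphere we use generic ones, which are matrices over a skew field. As in the anisotropy method of \cite{PP,APP21,APP25}, we work in characteristic $2$ and recover an element from its square.

Section~\ref{sec:results} states the results behind Theorem~\ref{thm:main}. Section~\ref{sec:half} passes from polytopes to spheres, and Section~\ref{sec:pure} from spheres to a vanishing theorem. That theorem is proved in Sections~\ref{sec:generic} and~\ref{sec:squares}. Section~\ref{sec:cubical} proves Theorem~\ref{thm:cubical} and can be read independently. Section~\ref{sec:outlook} records what remains open.

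\section{The results behind the main theorem}\label{sec:results}

Throughout, $\fld$ is the field with two elements, and unadorned tensor products are over $\fld$. A \Defn{homology sphere of rank $r$} is a simplicial complex $\Sigma$ in which the link of every face $F$, including $F=\varnothing$, has the $\fld$-homology of $S^{r-1-|F|}$. Its face ring $\fld[\Sigma]$ has Hilbert series $h(\Sigma;t)/(1-t)^r$, and we write
\[h(\Sigma;t)\ =\ \sum_j\gamma_j(\Sigma)\,t^j(1+t)^{r-2j}.\]

\subsection{A sum over links}
Let $P$ be Gorenstein, with $p$ and $a$ as above, and let $\Gamma$ be a unimodular triangulation of $P$. We regard its vertices as points of $\Z^d\times\{1\}$. A face $F\in\Gamma$ is \Defn{characteristic} if
\[\sum_{v\in F}v\ \equiv\ p\pmod{2\Z^{d+1}}.\]

\begin{thm}\label{thm:half}
Every characteristic face $F$ is an interior face of $\Gamma$, the number $e(F)=\frac{|F|-a}{2}$ is a nonnegative integer, and
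\[h^\ast_P(t)\ =\ \sum_{F\text{ characteristic}}t^{e(F)}\,h(\lk F;t).\]
\end{thm}

\begin{ex}
Take three times the standard triangle, with its usual triangulation into nine triangles. The characteristic faces are the central vertex and the three corner triangles. Indeed, $h^\ast_P(t)=(1+4t+t^2)+3t$.
\end{ex}

The summands are handled by the next statement.

\begin{thm}\label{thm:sphere}
If $\Sigma$ is a flag homology sphere, then $\gamma_j(\Sigma)\ge0$ for all $j$.
\end{thm}

This is Gal's conjecture \cite{Gal}, for homology spheres over $\fld$. It extends a conjecture of Charney and Davis \cite{CD}. Published cases include rank at most $5$ \cite{DO,Gal} and barycentric subdivisions \cite{Karu}. We need the general statement and know of no proof in print, so we include a complete one.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
If $\Gamma$ is flag, then the link of an interior face $F$ is a flag sphere of rank $d+1-|F|=s-2e(F)$. Hence Theorem~\ref{thm:half} gives
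\[\gamma_j(P)\ =\ \sum_{F\text{ characteristic}}\gamma_{j-e(F)}(\lk F),\]
and every term is nonnegative by Theorem~\ref{thm:sphere}.
\end{proof}

\subsection{Linear forms of square zero}
Let $\Sigma$ be a flag complex with vertex set $[n]=\{1,\dots,n\}$, and put
\[A_\Sigma\ =\ \fld\langle y_1,\dots,y_n\rangle\big/\big(y_v^2\ \text{ for }v\in[n],\quad y_vy_w+y_wy_v\ \text{ for }\{v,w\}\in\Sigma\big).\]
For a left $A_\Sigma$-module $U$, the linear form
\[\delta\ =\ \sum_v x_v\otimes y_v\]
acts on $\fld[\Sigma]\otimes U$, and $\delta^2=0$. We denote the cohomology by $H^i(\Sigma;U)$. The same form acts with degree $-1$ on $\fld[\Sigma]^\vee\otimes U$, where $\fld[\Sigma]^\vee$ is the graded dual. We denote that homology by $H_i(\Sigma;U)$. The dual space $U^\ast$ is an $A_\Sigma$-module by transposing each $y_v$, and
\begin{equation}\label{eq:dual}
H_i(\Sigma;U)^\ast\ =\ H^i(\Sigma;U^\ast).
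\end{equation}

For a face $F$, let $\Lambda_F=\fld[y_v:v\in F]/(y_v^2)$, and write $y_F=\prod_{v\in F}y_v$ and $x_F=\prod_{v\in F}x_v$. We call $U$ \Defn{locally free} if it is free over every $\Lambda_F$. In that case
\[U_F\ :=\ y_FU\ =\ \bigcap_{v\in F}\ker y_v\]
is a locally free $A_{\lk F}$-module, and $(U_F)_T=U_{F\cup T}$ for $T\in\lk F$.

\begin{thm}[Concentration]\label{thm:conc}
Let $\Sigma$ be a flag homology sphere of rank $r$ on $[n]$. There are a skew field $D$ of characteristic $2$ and an $(A_\Sigma,D)$-bimodule $V$, locally free and of dimension $2^n$ over $D$, such that for every face $F$,
\[H_i(\lk F;V_F)\ =\ 0\qquad\text{unless}\quad 2i=r-|F|.\]
\end{thm}

This is a version in characteristic $2$ of the Singer conjecture for right-angled Coxeter groups, through which Davis and Okun \cite{DO} approached the Charney--Davis conjecture. Skew field coefficients were brought to this problem by Avramidi, Okun and Schreve \cite{AOS24,AOS26}. They also showed that the analogous vanishing fails in odd characteristic \cite{AOS21}.

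\section{From Gorenstein polytopes to spheres}\label{sec:half}

We leave the triangulation alone, and instead move the lattice by half of $p$.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:half}}]
Put $C=\cone(P)$ and $L=\frac p2+\Z^{d+1}$. The Gorenstein condition says that $u(p)=1$ for every primitive inner facet normal $u$ of $C$, see \cite[Chapter 6]{BG}. So each such $u$ takes values in $\frac12+\Z$ on $L$. This has two consequences: $L$ does not meet $\partial C$, and
\begin{equation}\label{eq:shift}
L\cap C\ =\ \tfrac p2+C\cap\Z^{d+1}.
\end{equation}
Hence the points of $L\cap C$, counted by height, have generating function $t^{a/2}\,\mathrm{Ehr}_P(t)$.

We now count them a second time. Every $q\in C$ is uniquely a sum $\sum c_vv$ with $c_v\ge0$ and $\supp c\in\Gamma$. Since $\Gamma$ is unimodular, $2q$ is a lattice point if and only if all $2c_v$ are integers. In that case let $F$ be the set of those $v$ for which $2c_v$ is odd. Then
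\[q\ =\ \tfrac12\sum_{v\in F}v+\sum_v b_vv,\qquad b_v\in\Z_{\ge0},\quad F\cup\supp b\in\Gamma,\]
and $q\in L$ if and only if $F$ is characteristic. So $L\cap C$ is in bijection with the pairs consisting of a characteristic face $F$ and a monomial $x^b$ of $\fld[\st F]$. This gives
\[t^{a/2}\,\mathrm{Ehr}_P(t)\ =\ \sum_{F\text{ characteristic}}t^{|F|/2}\,\frac{h(\lk F;t)}{(1-t)^{d+1}},\]
which is the formula.

Finally, for characteristic $F$ the point $\frac12\sum_{v\in F}v$ lies in $L\cap C$. It is therefore not on $\partial C$, so $F$ is interior. By \eqref{eq:shift}, its height $|F|/2$ exceeds $a/2$ by a nonnegative integer.
\end{proof}

\section{From concentration to $\gamma$-positivity}\label{sec:pure}

Here we deduce Theorem~\ref{thm:sphere} from Theorem~\ref{thm:conc}. Taking the Euler characteristic for $F=\varnothing$ would give the sign of $\gamma_{r/2}$ only. To reach the other coefficients, we assemble the homology of all links into one free resolution.

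\subsection{A smaller complex}

\begin{lem}\label{lem:cell}
If $\Sigma$ is flag and $U$ is locally free, then $H_\ast(\Sigma;U)$ is the homology of the complex with terms
\[C_i(\Sigma;U)\ =\ \bigoplus_{T\in\Sigma,\ |T|=i}U_T,\]
whose differential is the sum of the inclusions $U_T\subset U_{T\setminus v}$.
\end{lem}

\begin{proof}
Send $(x^b)^\vee\otimes u$ to $y_Tu\in U_T$ if $x^b=x_T$ is squarefree, and to $0$ otherwise. This is a chain map, because $y_{T\setminus v}y_v=y_T$ and $y_Ty_v=0$ for $v\in T$. Filter both complexes by the size of the support. The graded piece of the source with support $T$ is a direct sum of copies of the tensor product, over $v\in T$, of the complexes
\[\Lambda_v\xleftarrow{\ y_v\ }\Lambda_v\xleftarrow{\ y_v\ }\cdots\]
starting in degree $1$. Its homology is $U/\sum_{v\in T}y_vU$, in degree $|T|$, and $y_T$ maps this isomorphically onto $U_T$.
\end{proof}

\subsection{A pure resolution}
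Let $\Sigma$, $D$ and $V$ be as in Theorem~\ref{thm:conc}, and put $V_F=0$ if $F$ is not a face. For a face $F$ and $v\in F$, the $D$-linear operator $y_v$ on $V_{F\setminus v}$ has kernel and image $V_F$. Therefore $\dim_DV_F=2^{n-|F|}$.

For $b\in\Z_{\ge0}^n$ let $Z(b)=\{v:b_v=0\}$, and define
\[M\ =\ \bigoplus_{b\in\Z_{\ge0}^n}V_{Z(b)}\,z^b\ \subset\ V\otimes\fld[z_1,\dots,z_n].\]
This is a finitely generated graded right module over $S=D[z_1,\dots,z_n]$, where the variables are central. The construction is an instance of Alexander duality for squarefree modules \cite{Roemer}.

\begin{lem}\label{lem:pure}
The $i$-th term of the minimal graded free resolution of $M$ has the form $S(r-n-2i)^{c_i}$, and
\begin{equation}\label{eq:gamma}
2^{n-2j}\,\gamma_j(\Sigma)\ =\ \sum_{i\ge j}(-1)^{i-j}\binom ij c_i.
\end{equation}
\end{lem}

\begin{proof}
We compute $\Tor^S(M,D)$ with the Koszul complex on $z_1,\dots,z_n$, one multidegree $b$ at a time. If some $b_v\ge2$, then this part of the Koszul complex is the cone of an isomorphism given by $z_v$, and so it is exact. Otherwise $b$ is the indicator vector of a set $[n]\setminus F$. The complex is then zero if $F\notin\Sigma$, and equals $C_\ast(\lk F;V_F)$ if $F\in\Sigma$. By Lemma~\ref{lem:cell} and Theorem~\ref{thm:conc}, it has $i$-th homology only if $n-|F|=n-r+2i$. This proves the first claim.

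Let $f(w)=\sum_{F\in\Sigma}w^{|F|}$. The definition of $\gamma(\Sigma)$ is equivalent to
\[f(w)\ =\ \sum_j\gamma_j(\Sigma)\,\big(w(1+w)\big)^j(1+2w)^{r-2j}.\]
The Hilbert series of $M$ over $D$, multiplied by $(1-t)^n$, is therefore
\[\sum_{F\in\Sigma}(2t)^{n-|F|}(1-t)^{|F|}\ =\ (2t)^nf\Big(\frac{1-t}{2t}\Big)\ =\ 2^nt^{n-r}\sum_j\gamma_j(\Sigma)\Big(\frac{1-t^2}{4}\Big)^j.\]
It also equals $t^{n-r}\sum_i(-1)^ic_it^{2i}$. Expanding in powers of $1-t^2$ gives \eqref{eq:gamma}.
\end{proof}

\subsection{Positivity}
Over a commutative field, the right side of \eqref{eq:gamma} is nonnegative by Boij--S\"oderberg theory. We use the line bundles of Eisenbud and Schreyer \cite{ES}, and give the argument in full because $D$ is not commutative.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:sphere} using Theorem~\ref{thm:conc}}]
Since $\gamma_0=1$, we may fix $j\ge1$. Choose a finite extension $K$ of $\fld$ and distinct elements $p_1,\dots,p_n\in K$. Let $Y=(\mathbb P^1_K)^j$, with affine coordinates $t_1,\dots,t_j$, and consider the sections
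\[\zeta_v\ =\ \prod_{l=1}^j(t_l-p_v)\]
of $\OO_Y(1,\dots,1)$. Substitute $\zeta_v$ for $z_v$ in the resolution of $M$. After a twist, we get a finite complex of quasi-coherent sheaves with $D$-linear differentials, whose $i$-th term is
\[\mathcal F_i\ =\ D^{c_i}\otimes\OO_Y(-1-2i,\ 1-2i,\ \dots,\ 2j-3-2i).\]

\emph{This complex is exact at every $i>0$.} Let $\OO$ be a local ring of $Y$, and trivialize the line bundles there. The resolution of $M$ is also free over $\fld[z]$, so we must show that $\Tor_i^{\fld[z]}(M,\OO)=0$ for $i>0$. Filter $M$ by the size of $Z(b)$. The quotients are direct sums of modules $\fld[z]/(z_v:v\in F)$. Their $\Tor$ with $\OO$ is the Koszul homology of $(\zeta_v)_{v\in F}$. For each $l$, at most one of the $t_l-p_v$ vanishes at the given point. So the $\zeta_v$ that are not units form a regular sequence, and the higher Koszul homology vanishes.

For $i<j$, one of the degrees in $\mathcal F_i$ is $-1$, so $\mathcal F_i$ has no cohomology. For $i\ge j$, its only cohomology is $B_i=H^j(Y,\mathcal F_i)$, and
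\[\dim_DB_i\ =\ [K:\fld]\,c_i\prod_{l=0}^{j-1}(2i-2l)\ =\ [K:\fld]\,2^j\,j!\,\binom ijc_i.\]
The hypercohomology spectral sequence thus has a single row. It identifies the homology of
\[\cdots\longrightarrow B_{j+1}\longrightarrow B_j\longrightarrow0\]
at $B_i$ with $H^{j-i}(Y,\mathcal G)$, where $\mathcal G$ is the cokernel of $\mathcal F_1\to\mathcal F_0$. This group is zero for $i>j$. Hence
\[\sum_{i\ge j}(-1)^{i-j}\dim_DB_i\ =\ \dim_DH^0(Y,\mathcal G)\ \ge\ 0,\]
and \eqref{eq:gamma} gives $\gamma_j(\Sigma)\ge0$.
\end{proof}

It remains to prove Theorem~\ref{thm:conc}.

\section{Generic coefficients}\label{sec:generic}

Fix a flag complex $\Sigma$ on $[n]$, and write $A=A_\Sigma$ and $R=\fld[\Sigma]$. The elements $s_v=1+y_v$ identify $A$ with the group algebra of the right-angled Coxeter group
\[W\ =\ \big\langle s_1,\dots,s_n\ \big|\ s_v^2=1,\ \ s_vs_w=s_ws_v\text{ for }\{v,w\}\in\Sigma\big\rangle.\]
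Let $G$ be the kernel of the abelianization $W\to(\Z/2\Z)^n$. By a \Defn{symmetry} we mean either conjugation by an element of $W$, or the inversion $g\mapsto g^{-1}$. These induce automorphisms, respectively an anti-automorphism, of $\fld[N]$ for each normal subgroup $N$ of $W$.

\subsection{The skew field}
We use three facts about free ideal rings, or firs. Such rings are hereditary, and principal ideal domains are examples.
\begin{enumerate}
\item[(F1)] A coproduct of firs over a common skew subfield is a fir \cite[Section 5.3]{Cohn95}.
\item[(F2)] A fir embeds in its universal localization at the set of all full matrices, and this localization is a skew field \cite[Section 7.5]{Cohn06}. Here a $k\times k$ matrix is full if it is not a product of a $k\times(k-1)$ matrix and a $(k-1)\times k$ matrix.
\item[(F3)] A universal localization $B\to B'$ is a ring epimorphism with $\Tor_1^B(B',B')=0$ \cite[Theorems 4.7 and 4.8]{Schofield}.
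\end{enumerate}
Recall that $B\to B'$ is a ring epimorphism if and only if multiplication $B'\otimes_BB'\to B'$ is bijective. The construction below goes back to Hughes and Lewin \cite{Hughes,Lewin}; our concern is to keep track of $\Tor$.

\begin{prp}\label{prp:field}
There is a ring epimorphism from $\fld[G]$ to a skew field $D$ such that all symmetries extend to $D$, and
\[\Tor_i^{\fld[G]}(D,D)=0\qquad\text{for all }i>0.\]
\end{prp}

\begin{proof}
STEP 1. \emph{A normal series with free quotients.} Let $W_j$ be the Coxeter group of the restriction of $\Sigma$ to $[j]$. Let $W\to W_j$ be the map that kills the other generators, and let $N_j$ be the intersection of its kernel with $G$. Then
\[1=N_n\subset N_{n-1}\subset\dots\subset N_0=G,\]
and all these groups are normal in $W$. We have
\[W_j\ =\ W_{j-1}\ast_{C}\big(C\times\langle s_j\rangle\big),\]
where $C$ is generated by the neighbors of $j$ in $[j-1]$. The image of $N_{j-1}$ in $W_j$ is normal and isomorphic to $N_{j-1}/N_j$. It maps trivially both to $W_{j-1}$ and to $(\Z/2\Z)^j$, so it meets both factors of the amalgam trivially. Hence it acts freely on the Bass--Serre tree, and is a free group.

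\smallskip
STEP 2. \emph{Induction along the series.} For the trivial group we take the field $\fld$. Let $N=N_j$ and $N'=N_{j-1}$, and suppose that $\fld[N]\to E$ has the asserted properties. As this map is an epimorphism, the extension of each symmetry to $E$ is unique. In particular $W$ acts on $E$, and elements of $N$ act by conjugation. So
\[B\ =\ E\otimes_{\fld[N]}\fld[N'],\qquad(e\otimes g)(e'\otimes g')=e\,g(e')\otimes gg',\]
is a ring, and the symmetries extend to it. Lifting a basis of the free group $N'/N$ exhibits $B$ as a coproduct over $E$ of skew Laurent polynomial rings. By (F1) it is a fir. Let $E'\supset B$ be the skew field given by (F2). An automorphism of $B$ preserves full matrices, and so does an anti-automorphism combined with transposition. Hence the symmetries extend to $E'$.

Every left $B$-module $U$ is a vector space over $E$. Therefore
\[\Tor_i^{\fld[N']}(B,U)\ =\ \Tor_i^{\fld[N]}(E,U)\]
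equals $U$ for $i=0$ and vanishes for $i>0$. By change of rings,
\[\Tor_i^{\fld[N']}(E',E')\ =\ \Tor_i^B(E',E').\]
By (F3), this is $E'$ for $i=0$ and zero for $i=1$. It is zero for $i\ge2$ because $B$ is hereditary.
\end{proof}

\subsection{Generic modules and their tensor squares}

\begin{dfn}
An $A$-module is \Defn{generic} if it has the form $V=\fld[W]\otimes_{\fld[G]}E$ for a left $D$-vector space $E$.
\end{dfn}

We make $V\otimes V$ an $A$-module by letting $y_v$ act as $y_v\otimes1+1\otimes y_v$. The relations of $A$ hold because the characteristic is $2$.

\begin{lem}\label{lem:generic}
Let $V$ be generic. Then
\begin{enumerate}
\item $V^\ast$ is generic,
\item $V$ and $V\otimes V$ are locally free, and
\item $H_i(\Sigma;V\otimes V)=0$ for all $i>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The group $G$ has finite index, so $V^\ast$ is induced from the contragredient module $E^\ast$. This is a left $D$-vector space, since inversion extends to $D$.

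(2) We have $V=\bigoplus_w w\otimes E$, with $w$ running over coset representatives of $G$. For a face $F$, the group generated by the $s_v$, $v\in F$, permutes the summands freely. Hence $V$ is free over $\Lambda_F$. Moreover, $\Lambda_F\otimes\Lambda_F$ is free over the subalgebra generated by the $y_v\otimes1+1\otimes y_v$, as a linear change of variables shows.

(3) Since $\Sigma$ is flag, $R$ is a Koszul algebra \cite{Froberg}, and its quadratic dual is $A$. So $A$ is Koszul too \cite{PolPos}, and the two-sided Koszul complex $A\otimes R^\vee\otimes A$, with differential
\[\alpha\otimes\varphi\otimes\beta\ \longmapsto\ \sum_v\big(\alpha y_v\otimes x_v\varphi\otimes\beta+\alpha\otimes x_v\varphi\otimes y_v\beta\big),\]
is a free bimodule resolution of $A$. Let $V'$ be $V$, made into a right module by inversion. Inversion fixes every $y_v$, so
\[H_i(\Sigma;V\otimes V)\ =\ \Tor_i^A(V',V)\ =\ \Tor_i^{\fld[G]}(V',E).\]
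The symmetries extend to $D$, so the right action of $\fld[G]$ on $V'$ extends to $D$. Thus $V'$ and $E$ are direct sums of copies of $D$, and Proposition~\ref{prp:field} applies.
\end{proof}

\section{Squares and the concentration theorem}\label{sec:squares}

From now until the end of this section, $\Sigma$ is a flag homology sphere of rank $r$.

\subsection{Stars and duality}

\begin{lem}\label{lem:duality}
Let $U$ be a locally free $A$-module.
\begin{enumerate}
\item For every face $F$, the cohomology of $(\fld[\st F]\otimes U,\delta)$ is $H^\ast(\lk F;U_F)$.
\item We have $H^i(\Sigma;U)\cong H_{r-i}(\Sigma;U)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\fld[\st F]=\fld[\lk F]\otimes\fld[x_v:v\in F]$, so the complex is the total complex of a first quadrant double complex. Since $U$ is free over $\Lambda_F$, the complex $\fld[x_v:v\in F]\otimes U$ has cohomology $U_F$, in degree $0$ only. The claim follows.

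(2) The ring $R$ is Cohen--Macaulay and is its own graded canonical module \cite[Section 5.6]{BH}. So the \v Cech complex gives an exact sequence of graded modules
\[0\to R\to\bigoplus_{|F|=1}R_{x_F}\to\dots\to\bigoplus_{|F|=r}R_{x_F}\to R^\vee\to0,\]
where $R^\vee$ is placed in nonpositive degrees. By dimension shifting, it suffices to show that $(R_{x_F}\otimes U,\delta)$ is exact for every nonempty face $F$.

Filter $R_{x_F}$ by the size of the face $T=F\cup\supp b$ attached to a monomial $x^b$. On the graded piece belonging to $T$, only the variables in $T$ act nontrivially. As $U$ is free over $\Lambda_T$, this piece of the complex is a direct sum of tensor products indexed by $v\in T$. For $v\in F$ the factor is $\fld[x_v^{\pm1}]\otimes\Lambda_v$, which is exact.
\end{proof}

\subsection{Recovering a cocycle from its square}
Let $V$ be generic. By Lemma~\ref{lem:generic} and Lemma~\ref{lem:duality}(2),
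\begin{equation}\label{eq:twocopies}
H^i(\Sigma;V\otimes V)=0\qquad\text{for }i<r.
\end{equation}
So a cocycle of degree less than $r/2$ with coefficients in $V$ has a square that is a coboundary. We show that the cocycle is then a coboundary itself. The argument imitates the construction of Steenrod squares, where the corresponding fact is that $\mathrm{Sq}^0$ is the identity.

\begin{prp}\label{prp:square}
If $V$ is generic and $F\in\Sigma$, then $H^i(\lk F;V_F)=0$ for $2i<r-|F|$.
\end{prp}

\begin{proof}
STEP 1. \emph{All stars at once.} Consider the operator $\delta_2=\sum_vx_v^2\otimes y_v$ of degree $2$ on $R\otimes V$. Every monomial of $R$ is uniquely of the form $x_Fx^{2b}$, with $F\in\Sigma$ and $x^b$ a monomial of $\fld[\st F]$. Hence
\begin{equation}\label{eq:frob}
(R\otimes V,\delta_2)\ \cong\ \bigoplus_{F\in\Sigma}(\fld[\st F]\otimes V,\delta),
\end{equation}
where degree $i$ in the summand $F$ corresponds to degree $|F|+2i$ on the left. By Lemma~\ref{lem:duality}(1), it suffices to show that $\delta_2$ is exact in all degrees less than $r$.

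\smallskip
STEP 2. \emph{Symmetric tensors.} On $R\otimes V\otimes V$, let $\delta'$ and $\delta''$ be the form $\delta$ acting through the first and the second copy of $V$. They commute and have square zero. The differential that computes \eqref{eq:twocopies} is $\partial=\delta'+\delta''$. Let $\tau$ exchange the two copies of $V$, and put $\nu=1+\tau$. We call an element \Defn{symmetric} if it lies in $\ker\nu$.

The rule $f\otimes u\mapsto f\otimes u\otimes u$ defines an isomorphism $R\otimes V\to\ker\nu/\operatorname{im}\nu$, as one sees by choosing a basis of $V$. Its inverse gives a surjection
\[\pi:\ \ker\nu\ \longrightarrow\ R\otimes V\]
with kernel $\operatorname{im}\nu$. For symmetric $c$ we have
\begin{equation}\label{eq:rules}
\partial c=\nu\delta'c\qquad\text{and}\qquad\pi(\delta'\delta''c)=\delta_2\pi(c).
\end{equation}
The first rule holds because $\tau\delta'=\delta''\tau$. For the second, note that $\delta'\delta''$ commutes with $\nu$, so we may take $c=f\otimes u\otimes u$. Then $\delta'\delta''c=\sum_{v,w}x_vx_wf\otimes y_vu\otimes y_wu$, and the terms with $v\ne w$ add up to an element of $\operatorname{im}\nu$.

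Every $\delta_2$-cocycle is the image under $\pi$ of a symmetric $\partial$-cocycle. Indeed, by \eqref{eq:frob} it is enough to consider a $\delta$-cocycle $\sum_bx^b\otimes u_b$ in $\fld[\st F]\otimes V$. Its square
\[\sum_{b,b'}x_Fx^{b+b'}\otimes u_b\otimes u_{b'}\]
is symmetric, is killed by $\delta'$ and $\delta''$, and is sent by $\pi$ to $\sum_bx_Fx^{2b}\otimes u_b$.

\smallskip
STEP 3. \emph{Induction.} We prove the following two statements for all $k<r$.
\begin{enumerate}
\item[$(a_k)$] Every symmetric $\partial$-cocycle of degree $k$ has the form $\delta'\delta''c+\partial e$ with $c$ and $e$ symmetric.
\item[$(b_k)$] The operator $\delta_2$ is exact in degree $k$.
\end{enumerate}
Both are trivial for $k<0$. By \eqref{eq:rules} we have $\pi(\delta'\delta''c+\partial e)=\delta_2\pi(c)$. Together with the last paragraph of Step 2, this shows that $(a_k)$ implies $(b_k)$.

To prove $(a_k)$, let $\omega$ be a symmetric cocycle of degree $k<r$. By \eqref{eq:twocopies} we can write $\omega=\partial\eta$. Then $\nu\eta$ is a symmetric cocycle, so $(a_{k-1})$ gives
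\[\nu\eta\ =\ \delta'\delta''c+\partial e\]
with $c$ and $e$ symmetric. Applying $\pi$ yields $\delta_2\pi(c)=0$. By $(b_{k-3})$ and \eqref{eq:rules}, we have $c=\delta'\delta''c_1+\nu g$ for some $c_1$ and $g$. As $\delta'\delta''=\partial\delta'$ has square zero and commutes with $\nu$, we get $\delta'\delta''c=\nu\partial\delta'g=\partial\nu\delta'g$. Therefore
\[\nu\eta\ =\ \partial e_1\ =\ \nu\delta'e_1,\qquad\text{where }e_1=e+\nu\delta'g\text{ is symmetric}.\]
So $\eta+\delta'e_1$ is symmetric, and $\omega=\delta'\delta''e_1+\partial(\eta+\delta'e_1)$ has the required form.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:conc}}]
Take $V=\fld[W]\otimes_{\fld[G]}D$. It is generic, hence locally free, and it is a right $D$-vector space of dimension $[W:G]=2^n$. Let $F$ be a face, so that $\lk F$ is a flag homology sphere of rank $r'=r-|F|$.

If $2i>r'$, then Lemma~\ref{lem:duality}(2) for $\lk F$ and Proposition~\ref{prp:square} give
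\[H_i(\lk F;V_F)\ \cong\ H^{r'-i}(\lk F;V_F)\ =\ 0.\]
Now let $2i<r'$. As $A_{\lk F}$-modules,
\[(V_F)^\ast\ \cong\ V^\ast\Big/\sum_{v\in F}y_vV^\ast\ \cong\ (V^\ast)_F.\]
By \eqref{eq:dual}, the dual of $H_i(\lk F;V_F)$ is therefore $H^i(\lk F;(V^\ast)_F)$. This vanishes by Proposition~\ref{prp:square}, since $V^\ast$ is generic.
\end{proof}

The proofs of Theorems~\ref{thm:sphere} and~\ref{thm:main} are now complete.

\section{Beyond flag triangulations: cubical spheres}\label{sec:cubical}

Let $X$ be a cubical $m$-sphere that immerses in a cube, with $m\ge2$. Its vertex links are homology spheres of rank $m$, and they need not be flag. We apply to them the generic Lefschetz theorem \cite{AHL,PP,APP21}, in the following form; see also \cite{KX}.

\begin{thm}\label{thm:g}
Let $\Sigma$ be a homology sphere of rank $m$. Let $K$ be an extension of $\fld$, and let $\theta_1,\dots,\theta_{m+1}\in K[\Sigma]$ be linear forms whose coefficients are algebraically independent over $\fld$. Then $\theta_1,\dots,\theta_m$ is a regular sequence, and multiplication by $\theta_{m+1}$ is injective on the degree $i$ part of $K[\Sigma]/(\theta_1,\dots,\theta_m)$ for all $i<m/2$.
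\end{thm}

\subsection{The linear form of a cubical complex}
Take one variable $x_c$ for each parallel class $c$ of edges, and let $K$ be any extension of $\fld$. The edges at a vertex $v$ lie in distinct classes. So $K[\lk v]$ is a quotient of the polynomial ring $K[x]$, in which the classes not present at $v$ act as zero. Consider the $K[x]$-module
\[N\ =\ \bigoplus_{v}K[\lk v],\]
and write $[v]$ for the generator of the summand at $v$. Then $x^b[v]\neq0$ if and only if some cube containing $v$ has $\supp b$ as its set of classes.

If the class $c$ is present at $v$, let $v_c$ be the other end of the corresponding edge. For $c\in\supp b$, we have $x^b[v]\ne0$ if and only if $x^b[v_c]\ne0$. Hence
\[\delta[v]\ =\ \sum_{c\text{ at }v}x_c\big([v]+[v_c]\big)\]
defines a $K[x]$-linear endomorphism of $N$ of degree $1$.

\begin{lem}\label{lem:cubes}
We have $\delta^2=0$ and $H^\ast(N,\delta)\cong H^\ast(X;K)$.
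\end{lem}

\begin{proof}
In $\delta^2[v]$, each edge at $v$ contributes twice the term $x_c^2([v]+[v_c])$. Each square at $v$, with classes $c$ and $c'$, contributes twice the product of $x_cx_{c'}$ with the sum of its four vertices. So $\delta^2=0$.

For a cube $\sigma$, let $x_\sigma$ be the product of the variables of its classes, and put $\varepsilon_\sigma=x_\sigma\sum_{v\in\sigma}[v]$. Then $\delta\varepsilon_\sigma$ is the sum of the $\varepsilon_{\sigma'}$ over the cubes $\sigma'$ having $\sigma$ as a facet. Thus the $\varepsilon_\sigma$ span a copy of the cellular cochain complex of $X$.

Filter $N$ by the dimension of the cube determined by a basis element $x^b[v]$. The graded piece belonging to $\sigma$ is the tensor product, over the classes $c$ of $\sigma$, of the complexes $x_cK[x_c]\otimes\fld[y_c]/(y_c^2)$ with differential $x_c\otimes y_c$. Here $1+y_c$ is the reflection of $\sigma$ in direction $c$. The cohomology of this piece is one-dimensional and spanned by $\varepsilon_\sigma$. So the inclusion of the cellular cochains is a quasi-isomorphism.
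\end{proof}

\subsection{The lower bounds}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:cubical}}]
Let $K=\fld(\theta_{l,c})$ be a field of rational functions, and put $\theta_l=\sum_c\theta_{l,c}x_c$ for $1\le l\le m+1$. Because $X$ immerses in a cube, these forms have algebraically independent coefficients on every vertex link. They commute with $\delta$, so
\[N_l\ =\ N/(\theta_1,\dots,\theta_l)N\]
is a complex.

For $l\le m$, the form $\theta_l$ is injective on $N_{l-1}$, and we get exact sequences
\[H^{i-1}(N_{l-1})\to H^i(N_{l-1})\to H^i(N_l)\to H^i(N_{l-1})\to H^{i+1}(N_{l-1}).\]
Starting from Lemma~\ref{lem:cubes} and using $m\ge2$, induction on $l$ gives
\[\dim H^0(N_m)=2^m\qquad\text{and}\qquad H^i(N_m)=0\quad\text{for }0<i<m.\]

Fix $j$ with $0\le j\le\frac{m-1}2$, and let $I=\theta_{m+1}N_m$. By Theorem~\ref{thm:g}, the map $\theta_{m+1}:N_m^i\to I^{i+1}$ is bijective for $i\le j$. So $H^i(N_m)\to H^{i+1}(I)$ is bijective for $i<j$ and injective for $i=j$. The long exact sequence of $0\to I\to N_m\to N_{m+1}\to0$ now shows that
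\[H^i(N_{m+1})=0\quad\text{for }0<i<j,\qquad\dim H^0(N_{m+1})\ \ge\ 2^{m+1},\]
with equality in the last formula if $j\ge1$. Put $\kappa_i=\dim N_{m+1}^i$. It follows that
\begin{equation}\label{eq:alt}
\kappa_j-\kappa_{j-1}+\dots+(-1)^j\kappa_0-(-1)^j2^{m+1}\ \ge\ 0.
\end{equation}
Indeed, this is clear for $j=0$, and for $j\ge1$ the left side is the dimension of the cokernel of $\delta:N_{m+1}^{j-1}\to N_{m+1}^j$.

By Theorem~\ref{thm:g} again, $\kappa_i=\sum_v\big(h_i(\lk v)-h_{i-1}(\lk v)\big)$ for $i\le j$. Write $g^c_i=h^c_i-h^c_{i-1}$. The definition of $h^c$ then gives
\[\kappa_0=g^c_1+2^{m+1}\qquad\text{and}\qquad\kappa_i=g^c_i+g^c_{i+1}\quad\text{for }1\le i\le j.\]
So the left side of \eqref{eq:alt} telescopes to $g^c_{j+1}$, which proves the theorem.
\end{proof}

\section{Outlook and open questions}\label{sec:outlook}

Theorem~\ref{thm:cubical} falls short of Conjecture~\ref{conj:Adin}. There are cubical polytopes in which two edges at a vertex are parallel \cite{SZ}. Our linear forms must be constant on parallel classes in order to commute with $\delta$, and they are then no longer generic on the links. We do not know how to remove this obstacle, even for Jockusch's inequality.

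Theorem~\ref{thm:main} settles Conjecture~\ref{conj:FH}, but it still needs a triangulation, whereas the unimodality theorem of \cite{APP25} needs none. It is natural to ask whether every Gorenstein polytope with a Koszul semigroup algebra has a $\gamma$-positive $h^\ast$-polynomial. The resolution in Section~\ref{sec:pure} depends on the monomial structure of the face ring, and we have no substitute for it.

Finally, all inequalities proved here are linear. They do not address the conjecture of Nevo and Petersen \cite{NP} that $\gamma$-vectors of flag spheres satisfy the Kruskal--Katona inequalities.

\end{document}
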